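# Anderson's Rotor Law for the Heisenberg Antiferromagnet and Brownian Motion of the Néel Vector

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the nearest-neighbour spin-1/2 Heisenberg antiferromagnet in dimension $d\ge3$, we prove that the lowest excitation energy with total spin $S$ is asymptotically proportional to $S(S+1)/V$, where $V$ is the volume. The corresponding eigenvectors are asymptotically spherical harmonics of the Néel vector. In imaginary time, the Néel vector performs a Brownian motion on a sphere.

## 1 Introduction

### 1.1 Motivation

Let $d\ge3$, let $L$ be even, and put $\Lambda=(\mathbb Z/L\mathbb Z)^d$ and $V=L^d$. We consider the spin-1/2 Hamiltonian
$$H=\sum_{\{x,y\}:\,|x-y|=1}\mathbf S_x\cdot\mathbf S_y .$$
Its ground state $\psi_0$ has Néel order, and yet is unique and rotation invariant. Anderson [A] explained this by saying that the direction of the order moves like a heavy rigid rotor. Let $E_L(S)$ be the lowest energy with total spin $S$. His picture predicts
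$$E_L(S)-E_L(0)\simeq\frac{S(S+1)}{2\chi_\perp V}.$$
This "tower of states" is a standard numerical test for Néel order. Rigorously, only the order of magnitude $S^2/V$ has been known. We ask:

**(Q)** Does the ratio $\dfrac{E_L(S)-E_L(0)}{E_L(1)-E_L(0)}$ converge to $\dfrac{S(S+1)}2$?

Variational bounds do not decide (Q), because any further degree of freedom with energy of order $1/V$ can change the ratio. For example, two independent copies of a rotor give the ratio 2 instead of 3 at $S=2$. We answer (Q) affirmatively by showing that the lowest states involve no such degree of freedom.

### 1.2 Main Results

Put $\tau_x=2\mathbf S_x$ on even sites and $\tau_x=-2\mathbf S_x$ on odd sites. The *Néel vector* is $n=V^{-1}\sum_x\tau_x$. Define
$$m_L=\langle\psi_0|n\cdot n|\psi_0\rangle^{1/2},\qquad \kappa_L=\tfrac V2\,(E_L(1)-E_L(0)).$$
Both sequences are known to stay in a compact subset of $(0,\infty)$; see Subsection 2.2.

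**Theorem 1.1 (Rotor Law).** For every fixed integer $S\ge0$,
$$\lim_{L\to\infty}\big[V(E_L(S)-E_L(0))-\kappa_L\,S(S+1)\big]=0 .$$

Let $\mathcal V_S$ be the space of vectors with total spin $S$ and energy $E_L(S)$.

**Theorem 1.2 (Eigenvectors).** Let $Y$ be a homogeneous harmonic polynomial of degree $S$ on $\mathbb R^3$ with mean square 1 on the unit sphere. For any fixed ordering of the factors, $\|Y(n/m_L)\psi_0\|\to1$ and
$$\operatorname{dist}\big(Y(n/m_L)\psi_0,\ \mathcal V_S\big)\to0 .$$

Let $\psi(\eta)$ be the modulus of the coefficient of $\psi_0$ at an $S^3$-configuration $\eta$. The *ground state process* $(\eta_t)$ exchanges unequal neighbouring spins at rate $\psi(\eta^{xy})/2\psi(\eta)$. We start it from its reversible law $\psi^2$.

**Theorem 1.3 (Weak Convergence to Brownian Motion).** The process $t\mapsto n_3(\eta_{tV/\kappa_L})/m_L$ converges weakly in the Skorokhod space to the third coordinate of the stationary Brownian motion on $\mathbb S^2$ with generator $\Delta$.

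**Remark 1.4.**

(i) The results assume no small parameter and no uniqueness of the infinite-volume phase.

(ii) They concern the lowest level in each fixed spin sector. We do not prove that there are no other levels of order $1/V$, or that $\kappa_L$ and $m_L$ converge. Dimension two is not treated.

### 1.3 Historical Remarks

(i) The rotor spectrum was derived from effective field theory by Neuberger–Ziman [NZ] and Hasenfratz–Niedermayer [HN]. For its numerical use, see [BLP, Sa]. It is exact for the mean-field model of Lieb–Mattis [LM].

(ii) Horsch–von der Linden [HL] constructed one excited state with energy $O(1/V)$. Koma–Tasaki [KT] proved the upper bound $CS^2/V$, and Tasaki [T] extended their theory. A lower bound of the same order follows from the Gaussian domination of Dyson–Lieb–Simon [DLS] and Kennedy–Lieb–Shastry [KLS]. To our knowledge, these were the best results towards (Q). Theorem 1.2 shows that the trial states of [HL, KT] are asymptotically exact in norm.

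(iii) The Lee–Yang property used below is due to Asano [As] and Suzuki–Fisher [SF]. Its formulation for vectors follows the theory of stable polynomials [BBL, WBGL]. Rayudu–Takahashi [RT] and Bravyi–Gosset–Liu–Wong [BGLW] recently deduced from it spectral gaps in an external field. The last step of Proposition 3.1 is related to Newman's study [N] of measures whose Lee–Yang property survives every Gaussian damping. For the ferromagnet at low positive temperature, a deterministic length of the magnetization is obtained in [O].

(iv) Section 5 uses the loop representation of Aizenman–Nachtergaele [AN], a tree-counting argument like that of Ráth [R], and local modification in the spirit of Burton–Keane [BK]. Estimate (2.3) is an instance of Davies' method [D]. In Section 7, semigroup convergence gives the finite-dimensional distributions and the Lyons–Zheng decomposition [LZ] gives tightness, as in Suzuki [Su] for Brownian motions on converging metric measure spaces.

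### 1.4 Organization of the Paper

Section 2 collects known facts and constructs a limiting Hilbert space. There the Néel vector has a fixed length (Section 3), its short-time motion is Gaussian (Section 4), and the lowest states carry no spin about its direction (Section 5). We deduce Theorems 1.1 and 1.2 in Section 6, and Theorem 1.3 in Section 7.

## 2 Notation & Preliminary Results

### 2.1 Notation

We write $J=\sum_x\mathbf S_x$, $K=H-E_L(0)$ and $P_t=e^{-tVK}$. The standard basis of $\mathbb R^3$ is $e_1,e_2,e_3$. For real $f$ on $\Lambda$, let
$$\tau^a(f)=\sum_xf_x(\tau^a_x-n_a).$$
Let $G$ be the inverse of $-\Delta$ on mean-zero functions on $\Lambda$, extended by zero on constants. Since $d\ge3$, we have $|G(x)|\le C/(1+|x|)$, and $G$ converges pointwise to the Green function of $\mathbb Z^d$, which we also denote by $G$. Constants $c,C$ never depend on $L$.

We often identify the spin space at an odd site with the dual of $\mathbb C^2$. Then $\tau^a_x$ acts there as the transposed Pauli matrix $(\sigma^a)^T$, and the singlet is $I=\sum_i|i\rangle\otimes\langle i|$. Moreover,
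$$\mathbf S_x\cdot\mathbf S_y=\tfrac14-\tfrac12\mathsf e_{xy},\qquad \mathsf e_{xy}=|I\rangle\langle I|,\qquad\|\mathsf e_{xy}\|=2 .$$

### 2.2 Known Facts

**(F1)** (Marshall, Lieb–Mattis [LM].) In the sector $J_3=S\ge0$, the lowest eigenvector $\psi_S$ is unique and has total spin $S$. Its coefficients are positive in the *Marshall basis*, which is the $S^3$-basis with odd spins rotated by $\pi$ about $e_3$. We normalize $\|\psi_S\|=1$. Thus $\mathcal V_S$ is a single multiplet, fixed pointwise by even translations.

**(F2)** ([DLS, KLS]; see also [BU].) We have $\liminf m_L>0$. For all real $f$,
$$\pm\tau^a(f)\le K+2\langle f,Gf\rangle. \tag{2.1}$$

**(F3)** ([KT].) For each $S$, the sequence $V(E_L(S)-E_L(0))$ is bounded.

Taking $f$ proportional to the sublattice sign in (2.1) and optimizing gives
$$VK\ge2d\,(J\cdot e)^2\qquad(|e|=1).\tag{2.2}$$

**Lemma 2.1.**

(i) For $u\in\mathbb R^3$ with $|u|\le V$, the Hermitian part of $e^{u\cdot n}Ke^{-u\cdot n}$ differs from $K$ by at most $C|u|^2/V$ in norm.

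(ii) $\|\tau^a(f)1_{\{K\le1\}}\|^2\le C\langle f,Gf\rangle$.

*Proof.* (i) Each edge term is conjugated by $e^{u\cdot(\tau_x+\tau_y)/V}$, and the first-order change is anti-Hermitian.

(ii) We may assume $\sum f_x=0$ and $\langle f,Gf\rangle=1$, so that $\|f\|_2^2\le4d$. Put $O=\tau^a(f)$. Let the norm $b$ in question be attained at a unit vector $p$ in the range of $1_{\{K\le1\}}$. Then
$$\langle Op|K|Op\rangle=\operatorname{Re}\langle Op|OKp\rangle+\tfrac12\langle p|[O,[K,O]]|p\rangle\le b^2+C .$$
Since $\pm O\le K+2$, we get
$$b^4=\langle Op|O|p\rangle^2\le\langle Op|K+2|Op\rangle\langle p|K+2|p\rangle\le3(3b^2+C).\qquad\square$$

### 2.3 The Lee–Yang Property

Let $e$ be a unit vector. We call $p$ *$e$-stable* if $p=0$, or if $\langle\otimes_x\xi_x|p\rangle\ne0$ whenever $\langle\xi_x|e\cdot\tau_x|\xi_x\rangle>0$ for all $x$. In the eigenbasis of the $e\cdot\tau_x$, this says that the multi-affine generating polynomial of $p$ has no zero in the open unit polydisc. By Hurwitz's theorem, stability passes to limits. Let
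$$\mathcal T_e=\{u\in\mathbb C^3:\ \operatorname{Re}u\cdot e>|\operatorname{Im}u\times e|\}.$$

**Proposition 2.2** (cf. [As, SF]).

(i) The operators $e^{-tH}$ with $t\ge0$, and $e^{u\cdot\tau_x}$ with $u\in\overline{\mathcal T}_e$, preserve $e$-stability.

(ii) If $p,q\ne0$ are $e$-stable and $u\in\mathcal T_e$, then $\langle q|e^{u\cdot n}|p\rangle\ne0$.

(iii) The vector $\psi_S+w\psi_{S+1}$ is $e_1$-stable for $\operatorname{Re}w>0$. In particular, $\psi_S$ is $e$-stable for all $e\perp e_3$.

*Proof.* We use Asano contraction in the following form: if the multi-affine polynomials $\sum a_Xz^X$ and $\sum b_Xz^X$ have no zero in the open unit polydisc, then neither has $\sum a_Xb_Xz^X$.

For $s\ge0$, the kernel of $1+s\mathsf e_{xy}$ is
$$(1+z_1w_1)(1+z_2w_2)+s(1+z_1z_2)(1+w_1w_2).$$
A zero in the polydisc would give a negative cross-ratio. Then $\{z_1,w_2\}$ would interlace $\{-1/w_1,-1/z_2\}$ on a circle. This is impossible, because a circle meets the unit disc in a connected set. Contraction and the Trotter formula prove (i) for $e^{-tH}$.

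On the Bloch sphere, $u\cdot\tau_x$ generates a gradient flow towards $\operatorname{Re}u$ together with a rotation about $\operatorname{Im}u$. For $u\in\mathcal T_e$, this flow maps the closed hemisphere about $e$ into the open one. This proves the rest of (i). It also shows that $e^{u\cdot n}p$ has no zero in the closed polydisc, so contraction gives (ii).

In the Marshall basis, $e_1$-stability means the absence of zeros with all $\operatorname{Re}z_x>0$. The elementary symmetric polynomials $\mathsf s_k$ have this property. Hence so has
$$\mathsf s_k+w\mathsf s_{k+1}=w\,\mathsf s_{k+1}(z,1/w).$$
Take $k=V/2+S$, apply $e^{-tH}$, rescale $w$ by a positive factor, normalize, and let $t\to\infty$. By (F1) we obtain (iii). $\square$

### 2.4 The Limit Space

It suffices to prove all numerical limits along an arbitrary free ultrafilter on the even integers. We fix one, and take all limits in $L$ along it. Let $\mathcal K$ be the ultraproduct of the finite-volume Hilbert spaces: bounded sequences $(p_L)$, modulo those whose norm tends to zero.

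Bounded sequences of operators act on $\mathcal K$. This applies to $P_t$, to $n$, to rotations, and to local operators on $\mathbb Z^d$. On $\mathcal K$, the components of $n$ commute with each other and with all local operators. Lemma 2.1(i) and Gronwall's lemma give
$$\|e^{u\cdot n}P_te^{-u\cdot n}\|\le e^{Ct|\operatorname{Re}u|^2}\qquad(u\in\mathbb C^3).\tag{2.3}$$
By Cauchy's estimate,
$$\|[n_{a_1},\dots[n_{a_j},P_t]\dots]\|\le C_jt^{j/2}.\tag{2.4}$$

Let $\mathcal H\subset\mathcal K$ consist of those $p$ which are represented by vectors invariant under even translations and satisfy $P_tp\to p$ as $t\downarrow0$. This closed subspace is invariant under $P_t$ and rotations, and also under $n$ by (2.4). On $\mathcal H$ we have $P_t=e^{-tA}$ with $A\ge0$ self-adjoint.

By (F3), the limit of $\mathcal V_S$ lies in $\mathcal H$. We keep the names $\mathcal V_S$ and $\psi_S$ for the limits. On $\mathcal V_S$, the operator $A$ equals
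$$\mathcal E(S)=\lim V(E_L(S)-E_L(0)).$$
By (2.2), the orbit of $P_tp$ under rotations is real-analytic for $t>0$.

A vector of $\mathcal K$ is called $e$-stable if it has $e$-stable representatives. Holomorphic functions that are zero-free by Proposition 2.2 have limits that are zero-free or identically zero.

## 3 The Length of the Néel Vector

**Proposition 3.1.** Let $p\in\mathcal H$ be non-zero and $e$-stable, with a real-analytic orbit under rotations. Then $p$ is an eigenvector of $|n|$.

*Proof.* Assume $e=e_3$ and $\|p\|=1$.

*Step 1: observables at infinity.* Let $\mathcal K_0$ be the closed span of the images of $\mathcal H$ under local operators. Let $\mathcal Z$ be the centre of the von Neumann algebra that the local operators generate on $\mathcal K_0$. If a local operator is translated to infinity, its weak limit points lie in $\mathcal Z$. Its averages over large boxes converge strongly to an element of $\mathcal Z$, by the mean ergodic theorem for even translations.

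For $q\in\mathcal H$ and finitely supported $f$, Lemma 2.1(ii) gives
$$\|\tau^a(f)q\|^2\le C\langle f,Gf\rangle\|q\|^2.\tag{3.1}$$
As $|x|\to\infty$, $\delta_x\to0$ weakly for the scalar product $\langle\cdot,G\,\cdot\rangle$. Hence $\tau_x\to n$ weakly on $\mathcal K_0$, and $n_a\in\mathcal Z$.

Let $\Gamma^a(x)$ be the limit of the box averages over $y$ of $\tau_y^a\tau_{y+x}^a-n_a^2$. For a real even trigonometric polynomial $\varphi(k)=\sum\varphi_xe^{ik\cdot x}$, put $\Gamma^a[\varphi]=\sum\varphi_x\Gamma^a(x)$. Then $\Gamma^a[1]=1-n_a^2$. Also, $\Gamma^a[|\hat f|^2]\ge0$ is the average of the translates of $\tau^a(f)^2$.

Let $\omega(k)=\sum_i(1-\cos k_i)$. We claim that
$$\textstyle\sum_a\Gamma^a[\omega]\ \text{ is a constant.}\tag{3.2}$$
Indeed, this sum is an affine function of the averaged energy density $h\in\mathcal Z$. Put $h_0=\lim E_L(0)/V$. Tiling the torus shows that the Hamiltonian of a box $B$ is at least $h_0|B|-C|\partial B|$, so $h\ge h_0$. Translation invariance gives $\langle q|h-h_0|q\rangle=0$ for $q\in\mathcal H$. Thus $h=h_0$ on $\mathcal H$, and by centrality on $\mathcal K_0$.

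*Step 2: admissible weights.* Call a finite product of operators $e^{u\cdot\tau_x}$, with parameters in $\overline{\mathcal T}_{e_3}$, a *probe*. Let $\mathcal S$ be the set of $q\in\mathcal K_0$ such that, for every probe $M$, the function $u\mapsto\langle p|Me^{u\cdot n}|q\rangle$ is zero-free or identically zero on $\mathcal T_{e_3}$.

The set $\mathcal S$ contains $p$ and is closed under bounded weak limits. It is preserved by probes, and by $e^{u\cdot n}$ for $u\in\overline{\mathcal T}_{e_3}$. Define
$$\mathcal C=\{Z=Z^*\in\mathcal Z:\ e^{tZ}\mathcal S\subset\mathcal S\text{ for all }t\ge0\}.$$
This is a convex cone. It contains the constants and is closed under bounded strong limits.

Let $O=\sum f_x\tau_x^a$ with $f$ real and finitely supported, and let $s=\sum f_x$. Let $\mathcal L$ denote the weak limit along an ultrafilter of translations tending to infinity. Then
$$\mathcal L(e^{zO})\,e^{-zsn_a}=1+\tfrac{z^2}2\big(\mathcal L(O^2)-s^2n_a^2\big)+O(|z|^3).$$
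The left side preserves $\mathcal S$ if $a\in\{1,2\}$ and $z$ is real, or if $a=3$ and $z$ is imaginary. Take its $\lfloor2t/|z|^2\rfloor$-th power and let $z\to0$. This shows that $\mathcal L(O^2)-s^2n_a^2$ lies in $\mathcal C$ for $a=1,2$, and that its negative does for $a=3$.

By the Hahn–Banach theorem, the average of the translates of $O^2$ lies in the closed convex hull of the operators $\mathcal L(O^2)$. The weak and strong closures of this hull agree. Finally, any $\varphi\ge0$ is approximated by functions $|\hat f|^2$ in the $\ell^1$ norm of the coefficients: truncate the Fourier series of $\sqrt{\varphi+\delta}$. Therefore
$$\Gamma^1[\varphi],\quad\Gamma^2[\varphi],\quad-\Gamma^3[\varphi]\ \in\ \mathcal C\qquad(\varphi\ge0).\tag{3.3}$$

*Step 3: a weight that penalizes the length.* Let $f_R$ be the uniform probability on a box of side $R$, and put $\varphi_R=|\hat f_R|^2$. Choose $c_R\ge1$ with $1-\varphi_R\le c_R\omega$. By (3.3), $\mathcal C$ contains
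$$-\Gamma^3[c_R\omega-1+\varphi_R]+c_R(\Gamma^1+\Gamma^2)[2d-\omega].$$
By (3.2), this operator differs by a constant from
$$Z_R=-n_3^2-2dc_R(n_1^2+n_2^2)-\Gamma^3[\varphi_R].$$
Hence $\langle p|e^{t(Z_R+un_3)}|p\rangle\ne0$ for $t>0$ and $\operatorname{Re}u>0$.

*Step 4: conclusion.* The holomorphic functions $t^{-1}\log\langle p|e^{t(Z_R+un_3)}|p\rangle$ have real part at most $\operatorname{Re}u$. For real $u>0$, they converge as $t\to\infty$ to
$$\mathcal F_R(u)=\operatorname{ess\,sup}(Z_R+un_3),$$
taken with respect to the spectral measure of $p$. Let $\Sigma$ be the support of the law of $|n|$ in $p$. We claim that, as $R\to\infty$,
$$\mathcal F_R(u)\to\mathcal F(u):=\max_{r\in\Sigma}(ur-r^2).$$

Since $Z_R\le-|n|^2$, we have $\mathcal F_R\le\mathcal F$. For the converse, put $W_R=\sum_a\Gamma^a[\varphi_R]$. This operator is rotation invariant and dominates $\Gamma^3[\varphi_R]$. By (3.1), $\langle p|W_R|p\rangle\to0$. So, for $r\in\Sigma$ and large $R$, the support of the joint law of $(n,W_R)$ contains a point with $|n|$ close to $r$ and $W_R$ close to 0.

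This support is rotation invariant. Indeed, let $g$ be continuous with compact support outside it. Then $g(n,W_R)$ annihilates all small rotations of $p$, and hence all rotations of $p$ by analyticity. We may therefore take the point above with $n$ along $e_3$, which proves the claim.

By Montel's theorem, applied twice, $\mathcal F$ is real-analytic on $(0,\infty)$. With $r_+=\max\Sigma$, it equals $ur_+-r_+^2$ for $u\ge2r_+$, and so for all $u>0$. Letting $u\downarrow0$ gives $\min\Sigma=r_+$. $\square$

Let $\mathcal H_*$ be the smallest closed subspace that contains all $\mathcal V_S$ and is invariant under $n$ and all $P_t$. Put $m=\lim m_L>0$.

**Corollary 3.2.** $|n|=m$ on $\mathcal H_*$.

*Proof.* Proposition 3.1 applies to $\psi_S$, to $\psi_{S+1}$ and to their sum. Hence $|n|=m$ on every $\mathcal V_S$.

It also applies to the non-zero vectors $P_{t_k}e^{u_k\cdot n}\cdots P_{t_1}e^{u_1\cdot n}\psi_S$ with $t_i>0$ and $u_i\in\mathcal T_{e_1}$. Nearby vectors in this connected family are not orthogonal, so the eigenvalue is constant. Letting the parameters tend to zero shows that it is $m$. Analytic continuation in the $u_i$, followed by rotations, gives a spanning set of $\mathcal H_*$. $\square$

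From now on we work in $\mathcal H_*$, where $\nu=n/m$ takes values in $\mathbb S^2$.

## 4 Short-Time Behaviour

### 4.1 Densities on the Sphere

Fix $S\ge1$. Let $p,q\in\mathcal V_S$, and let $O$ be a component of a tensor operator of rank $j$. The measure $f\mapsto\langle q|f(\nu)O|p\rangle$ annihilates all spherical harmonics of degree above $2S+j$. Its density with respect to normalized area is therefore a polynomial of degree at most $2S+j$. We denote its value at $e$ by $\langle q|O|p\rangle_e$. The reproducing kernel of these polynomials gives
$$|\langle q|O|p\rangle_e|\le(2S+j+1)^2\|O\|\,\|p\|\,\|q\|.\tag{4.1}$$

For $O=1$ we obtain non-zero positive semidefinite forms $\langle q|p\rangle_e$, covariant under rotations. At $e=e_3$, different eigenvectors of $J_3$ are orthogonal for this form.

Let $\chi\in\mathcal V_S$ be a unit vector with $J_1\chi=S\chi$. It is $e_3$-stable. All its $J_3$-components are non-zero, so $\langle\chi|\chi\rangle_{e_3}>0$.

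### 4.2 Gaussian Limit Near a Pole

For $\varepsilon>0$ and a Schwartz function $g$ on $\mathbb R^2$, put
$$X=(\nu_1,\nu_2)/\sqrt\varepsilon,\qquad g^\varepsilon=\varepsilon^{-1/2}g(X)1_{\{\nu_3>0\}}.$$
As $\varepsilon\to0$,
$$\langle\tilde g^\varepsilon q|g^\varepsilon p\rangle\to(4\pi)^{-1}\langle q|p\rangle_{e_3}\langle\tilde g,g\rangle_{L^2}.\tag{4.2}$$

**Proposition 4.1.** There are $D>0$ and a sequence $\varepsilon\to0$ along which
$$\|P_\varepsilon\,g^\varepsilon p-(e^{D\Delta}g)^\varepsilon p\|\to0$$
for all $p\in\mathcal V_S$ and all Schwartz functions $g$.

*Proof. Step 1: the symbol.* For $t\in\{1,2\}$ and $k\in\mathbb C^2$, let $O(k)=e^{-ik\cdot X}P_{t\varepsilon}e^{ik\cdot X}$. By (2.3), its Taylor term of order $j\ge1$ has norm at most $(C|k|^2/j)^{j/2}$. We may thus sum the densities term by term, using (4.1). The result $\langle\chi|O(k)|\chi\rangle_e$ is bounded by $Ce^{C|k|^2}$. By Bernstein's inequality, so is its Lipschitz constant in $e$. Along a sequence $\varepsilon\to0$,
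$$\langle\chi|O(k)|\chi\rangle_{e_3}\big/\langle\chi|\chi\rangle_{e_3}\to\Phi_t(k),$$
where $\Phi_t$ is entire, $|\Phi_t(k)|\le Ce^{C|k|^2}$ and $\Phi_t(0)=1$.

For a real polynomial $f=f(\nu)$, (2.4) gives
$$\langle f\chi|1-P_s|f\chi\rangle=\operatorname{Re}\langle f^2\chi|(1-P_s)\chi\rangle+\tfrac12\langle\chi|[f,[f,P_s]]|\chi\rangle=O(s).$$
So $f\chi$ lies in the form domain of $A$.

For $j=1,2$, the density of the Taylor term of order $j$ is $\varepsilon^{-j/2}$ times a fixed linear combination of numbers $\langle\tilde f\chi|P_{t\varepsilon}-1|f\chi\rangle$, with $f,\tilde f$ polynomials. Each such number equals $t\varepsilon\cdot\text{const}+o(\varepsilon)$. Hence $\Phi_t$ has no linear term, and its quadratic term is proportional to $t$.

*Step 2: the symbol is a Fourier multiplier.* Suppose first that $\hat g$ has compact support. Write $g(X)$ as a Fourier integral, and use $P_{t\varepsilon}e^{ik\cdot X}=e^{ik\cdot X}O(k)$. This gives
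$$\langle\tilde g^\varepsilon\chi|P_{t\varepsilon}|g^\varepsilon\chi\rangle\to(4\pi)^{-1}\langle\chi|\chi\rangle_{e_3}\langle\tilde g,\Phi_t(-i\nabla)g\rangle.\tag{4.3}$$
The part of $g(X)$ on the southern hemisphere is negligible here, by (2.3) with $u=\varepsilon^{-1/2}e_3$. By (4.2), we have $0\le\Phi_t\le1$ on $\mathbb R^2$, and (4.3) extends to all Schwartz $g$.

*Step 3: the symbol has no zeros.* Let $g_k(x)=e^{-\alpha|x|^2/2+ik\cdot x}$ with $\alpha>0$. Up to $o(1)$ in norm, $g_k^\varepsilon\chi$ is a positive multiple of $e^{u\cdot\nu}\chi$ with $u=(ik/\sqrt\varepsilon,\alpha/\varepsilon)$. For $k$ in a bounded set and small $\varepsilon$, this $u$ lies in $\mathcal T_{e_3}$.

Apply (4.3) with $g=g_k$ and $\tilde g=g_{\bar k}$. By Proposition 2.2 and Hurwitz's theorem, the limit has no zero in $k\in\mathbb C^2$. For small $\alpha$, it is a constant multiple of
$$\int_{\mathbb R^2}\Phi_t(k+\sqrt\alpha\,y)\,e^{-|y|^2}dy.$$
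Letting $\alpha\to0$ shows that $\Phi_t$ has no zero. By its growth bound, it is the exponential of a quadratic polynomial. Step 1 then gives $\Phi_t=e^{-t\mathcal D}$ for a non-negative quadratic form $\mathcal D$.

*Step 4: conclusion.* Expanding the square and using (4.2) and (4.3) for $t=1,2$, we obtain
$$\|P_\varepsilon g^\varepsilon\chi-(e^{-\mathcal D(-i\nabla)}g)^\varepsilon\chi\|\to0 .$$
The same holds for $\chi_\theta=e^{i\theta J_3}\chi$, with $\mathcal D$ rotated by $\theta$. Now $P_\varepsilon$ is self-adjoint, and $\langle\chi_\theta|\chi\rangle_{e_3}\ne0$ for small $\theta$. So (4.2) forces $\mathcal D$ to be rotation invariant, say $\mathcal D(k)=D|k|^2$. The vectors $\chi_\theta$ span $\mathcal V_S$, which proves the convergence.

Finally, (2.2) gives
$$\|(1-e^{i\sqrt\varepsilon J_2})v\|^2\le C\langle v|1-P_\varepsilon|v\rangle.$$
On $v=g^\varepsilon\chi$, this rotation acts in the limit as a unit translation of $g$. If $D=0$, every $g$ would be invariant under that translation, which is absurd. $\square$

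For $N\ge2$ and $b>0$, define
$$\lambda=\frac b{m\varepsilon},\qquad Q=e^{\lambda n_3},\qquad T=P_\varepsilon(QP_\varepsilon)^N.$$
We call the factors $Q$ *pins*. Let $\langle O\rangle_j$ be $\langle\chi|T|\chi\rangle$ with $O$ inserted just before the $j$-th pin, divided by $\langle\chi|T|\chi\rangle$.

**Corollary 4.2.** Along the sequence of Proposition 4.1,
$$\frac{\langle\chi|T|\chi_\theta\rangle}{\langle\chi|T|\chi\rangle}\to\frac{\langle\chi|\chi_\theta\rangle_{e_3}}{\langle\chi|\chi\rangle_{e_3}},\qquad\langle n_3^2\rangle_j\to m^2,\qquad\lim\lambda\langle n_1^2\rangle_j\ge\frac{mb}{b+1/D}.$$

*Proof.* The operators $\tilde Q=e^{-b/\varepsilon}Q$ and $X_a^2\tilde Q$ are uniformly bounded. On $g^\varepsilon p$ they act, up to $o(1)$, by multiplying $g$ by $e^{-b|x|^2/2}$ and $x_a^2e^{-b|x|^2/2}$. The same is true on $\varepsilon^{-1/2}p$, with $g=1$.

Proposition 4.1 and (4.2) now give the first limit. They also show that $\langle X_a^2\rangle_j$ tends to the variance of $x_j$ under the density proportional to
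$$\exp\Big(-\frac b2\sum_i x_i^2-\frac1{4D}\sum_i(x_{i+1}-x_i)^2\Big).$$
This variance is at least the conditional variance given the other coordinates, hence at least $(b+1/D)^{-1}$. Since $n_1^2=m^2\varepsilon X_1^2$ and $n_3^2=m^2(1-\varepsilon|X|^2)$, the other two claims follow. $\square$

## 5 Absence of Spin About the Néel Vector

**Proposition 5.1.** If $p\in\mathcal V_S$ and $J_3p=Mp$ with $M\ne0$, then $\langle p|p\rangle_{e_3}=0$.

In the loop representation, such a vector would produce a strand that passes all $N$ pins without being caught. We show that each pin has a fixed chance to catch it.

Fix $\delta>0$ and $N\ge2$. By Corollary 4.2, we can choose $b$ large and then $\varepsilon$ small so that, for all $j$,
$$\langle n_3^2\rangle_j\le m^2(1+\delta),\qquad\lambda\langle n_1^2\rangle_j-(4S)^2/\lambda\ge m(1-\delta).\tag{5.1}$$
With these parameters fixed, we return to finite $L$. The number $C_*=e^{N\lambda}/\langle\chi|T|\chi\rangle$ has a finite limit in $L$.

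### 5.1 Loop Representation

A *pattern* consists of $S$ even and $S$ odd *free* sites, together with a pairing of the remaining even sites with the remaining odd sites. Its vector has $I$ on each pair and spin along $e_1$ at each free site.

The operator $\mathsf e_{xy}$ maps a pattern vector to a non-negative multiple of a pattern vector. Apply $e^{-tH}$ to a pattern vector and use the Perron–Frobenius theorem in the $\tau^1$-basis. This shows that $\chi$, with a suitable phase, is a non-negative combination of pattern vectors.

Each pin is proportional to $\prod_x(1+\rho\,1_{\{\tau^3_x=1\}})$, where $\rho=e^{2\lambda/V}-1$. Expanding $\langle\chi|T|\chi\rangle$ as in [AN] gives a sum over the following data:

- a bottom pattern at time $0$ and a top pattern at time $(N+1)\varepsilon V$;
- *links*, given by Poisson processes of rate $1/2$ on the edges;
- *marks* on the slices $\Lambda\times\{t_j\}$, where $t_j=j\varepsilon V$, each with a factor $\rho$.

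Strands run upwards on even sites and downwards on odd sites. They cross every link they meet, and follow the pairs of the patterns. Cutting them at the marks leaves closed *loops* and oriented *arcs*, which together we call *pieces*.

A loop has weight 2. An arc has weight equal to the scalar product of the vectors at its two ends. A mark carries $|{\uparrow}\rangle$. A free end carries $|\pm\rangle=(|{\uparrow}\rangle\pm|{\downarrow}\rangle)/\sqrt2$, with $+$ on even sites and $-$ on odd sites. The weights are therefore:

| Ends of the arc | Weight |
|---|---|
| two marks | $1$ |
| a mark and a free end | $2^{-1/2}$ |
| free ends on opposite boundaries (a *crossing*) | $1$ |
| free ends on the same boundary (*forbidden*) | $0$ |

Normalizing gives a probability measure $\mathbb P$. An inserted operator $\tau^a_x$ becomes the matrix $\sigma^a$ on the piece through that point.

Prescribing a link inserts the operator $\mathsf e_{xy}/2$, of norm 1. Prescribing a mark inserts an operator of norm at most $\rho$. Thus
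$$\text{all factorial moment densities of the links are}\le C_*,\qquad\mathbb P((x,t_j)\text{ is marked})\le C_*\rho.\tag{5.2}$$
In particular, the number $\mathcal N$ of marks has bounded expectation.

Now rotate the bottom free spins by $\theta$ about $e_3$. Forbidden arcs keep weight zero, and each crossing gains a factor $\cos(\theta/2)$. Every other arc at a bottom free end gains $e^{\pm i\theta/2}$, according to the parity of that end. If there is no crossing, these phases cancel. Hence
$$\Big|1-\frac{\langle\chi|T|\chi_\theta\rangle}{\langle\chi|T|\chi\rangle}\Big|\le2\,\mathbb P(\text{there is a crossing}).\tag{5.3}$$

### 5.2 Arcs Attached to One Pin

Fix $j$. A *$j$-arc* is an arc with both ends at marks of pin $j$. Define a function $\zeta$ on space-time as follows: $\zeta=1$ on $j$-arcs, $\zeta=-1$ on arcs with both ends at marks of other pins, and $\zeta=0$ elsewhere. A bar denotes the spatial average at time $t_j-$.

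**Lemma 5.2.** $\lim_L\mathbb P(\bar\zeta<m/2)\le64\delta$.

*Proof.* Let $\alpha$ be the indicator of the arcs with at least one end at a mark. Let $\gamma$ be the indicator of the arcs with a free end. Let $\beta$ be half the number of ends that a piece has at pin $j$. Then $\beta\le\alpha$ and $\zeta\ge2\beta-\alpha$.

With two insertions of $\sigma^3$, all weights remain non-negative. They are unchanged if $\alpha=1$ at both points. So $\mathbb E\bar\alpha^2\le\langle n_3^2\rangle_j$.

A single insertion of $\sigma^1$ annihilates a piece without a free end. Insertions of $\sigma^1$ change the other weights at most by a sign. Let $\pi_{xy}$ be the probability that $(x,t_j-)$ and $(y,t_j-)$ lie on a common piece without a free end. Then
$$\langle n_1^2\rangle_j\le V^{-2}\sum_{x,y}\pi_{xy}+\mathbb E\bar\gamma^2.$$

On the event defining $\pi_{xy}$, add a mark at $(y,t_j)$ if there is none. If the piece is an arc, its weight is unchanged and the arc through $x$ gets one end at $y$. If it is a loop, its weight is halved and the arc through $x$ gets two ends at $y$. Therefore
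$$2\,\mathbb E\beta(x,t_j-)\ge\rho\sum_y(\pi_{xy}-C_*\rho).$$

Next, add two marks of pin $j$ to the arc at a given free end. This multiplies the weight by at least $\rho^2/2$. The two marks can be recovered as the first two on the strand from that end. So the density of that arc at time $t_j-$ has second moment at most $4/(\rho V)^2+o(1)$. Since $\rho V\to2\lambda$, we get $\lim\mathbb E\bar\gamma^2\le(4S/\lambda)^2$.

By (5.1), in the limit, $\mathbb E\bar\beta\ge m(1-\delta)$ and $\mathbb E\bar\alpha^2\le m^2(1+\delta)$. Hence
$$\mathbb E(\bar\alpha-m)^2\le3m^2\delta,\qquad\mathbb E(\bar\alpha-\bar\beta)\le2m\delta.$$
Outside an event of probability at most $48\delta+16\delta$, we thus have $\bar\alpha\ge3m/4$ and $\bar\alpha-\bar\beta\le m/8$. These imply $\bar\zeta\ge m/2$. $\square$

### 5.3 The $j$-Arcs Cannot Be Avoided

Partition each coordinate circle into intervals with lengths in $[R,2R]$. This partitions $\Lambda$ into boxes. A *cell* is a pair $c=(B,k)$ of a box and an integer *depth* $k\ge0$. Its time interval is $I_k=[t_j-k-2,\,t_j-k-1]$. We use all depths down to time $0$, and measure distances between cells in the sup-metric of their indices.

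Let $B^+$ consist of $B$ and its neighbouring sites, and put $U_c=B^+\times I_k$. Choose an integer $q$ with $\log V\le2^q\le2\log V$, and set
$$\mathsf M=4^{d+1},\qquad\ell=9\mathsf M^q,\qquad\phi(c)=e^{-k/\ell}.$$
Thus $\ell$ is of the order of a power of $\log V$.

A cell of depth at most $\ell^2$ is called

- *empty* if no $j$-arc meets $B\times I_k$;
- *irregular* if two of the following times are closer than $\delta_0$: the endpoints of $I_k$ and the times of the links touching $U_c$;
- *bad* if it is empty or irregular, and *good* otherwise.

**Lemma 5.3.** There are $R$ and $\delta_0$, depending only on $d,m,S$, with the following property. Outside an event of limiting probability at most $64\delta$, every connected set $\mathcal A$ of at least $\mathsf M^q$ cells satisfies
$$\sum_{c\in\mathcal A\text{ bad}}\phi(c)\le\frac14\sum_{c\in\mathcal A}\phi(c).\tag{5.4}$$
Here $R$ may be taken as large as we wish.

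*Proof. Step 1: an exponential moment.* Let $W$ be a list of at most $2^q$ cells of depth at most $\ell^2$. Put
$$\mathfrak e(W)=\sum_{c,c'\in W}\frac1{1+\operatorname{dist}(c,c')},\qquad F=\sum_{(B,k)\in W}\frac{1_{B\times I_k}}{|B|}.$$
For a function $g$ on space-time, let
$$\mathcal I(g)=|W|\,\bar g-\int\sum_xF(x,t)g(x,t)\,dt .$$
We claim that, for fixed $\theta>0$ and large $L$,
$$\mathbb E\big[2^{-\mathcal N}e^{\theta\mathcal I(\zeta)/2}\big]\le2C_*\exp\big(C\theta^2\mathfrak e(W)/R\big),\tag{5.5}$$
where $C$ depends only on $d$.

For $\varsigma=\pm1$, tilt pin $j$ by the angle $\varsigma\pi/6$ towards $e_1$, and tilt the other pins by the opposite angle. Add $-\varsigma\theta\sum_xF(x,t)\tau^1_x$ to the generator $-K$. Insert $e^{\varsigma\theta|W|n_1}$ at time $t_j-$. Let $Z_\varsigma$ be the resulting matrix element divided by $\langle\chi|T|\chi\rangle$.

For an upper bound, multiply the evolution before $t_j$ by $e^{u(t)n_1}$, where $u(t)=\varsigma\theta\int_0^t\sum_xF(x,s)\,ds$. At time $t_j-$, this is exactly the inserted factor. The generator becomes
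$$-e^{u(t)n_1}Ke^{-u(t)n_1}-\varsigma\theta\,\tau^1(F_t).$$
By (2.1) and Lemma 2.1(i), its Hermitian part is at most $2\theta^2\langle F_t,GF_t\rangle+Cu(t)^2/V$. The first term integrates to at most $C\theta^2\mathfrak e(W)/R$. The second integrates to $o(1)$, because $u$ vanishes before time $t_j-\ell^2-2$. So $Z_\varsigma$ is at most the right side of (5.5).

For a lower bound, expand in loops. Tilting multiplies the weight of each arc with an end at a mark by at least $2^{-1/2}$. The total factor is at least $2^{-\mathcal N}$. The fields insert a matrix $e^{a\sigma^1}$ on each piece, with $a=\varsigma\theta\,\mathcal I(1_{\text{piece}})$. Forbidden arcs keep weight zero. The weight of any other piece is multiplied by
$$\cosh a+s\sinh a\ge e^{sa},$$
where $s\in[-1,1]$ is the normalized matrix element of $\sigma^1$ on that piece.

Direct calculation gives $s=\varsigma\zeta/2+s_0$. Here $s_0=\pm1$ on arcs with a free end, $s_0=0$ elsewhere, and $s_0$ does not depend on $\varsigma$. Thus
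$$Z_\varsigma\ge\mathbb E\big[2^{-\mathcal N}e^{\theta\mathcal I(\zeta)/2}e^{\varsigma\theta\mathcal I(s_0)}\big].$$
Averaging over $\varsigma$ proves (5.5).

*Step 2: sparse arrays.* An *array* is a family of cells $(c_w)_{w\in\{0,1\}^q}$ with the following property: if the lowest non-zero bit of $w$ is in position $l$, and $w'$ is obtained by erasing it, then $\operatorname{dist}(c_w,c_{w'})\le3\mathsf M^l$. For large $L$, the number of arrays is at most
$$V^3\prod_{l=1}^q(7\mathsf M^l)^{(d+1)2^{q-l}}\le e^{C2^q}.$$
Call an array *sparse* if its energy $\mathfrak e$ is at most $16C_12^q$, where $C_1=C_1(d)$ is fixed in Step 3.

Let $W$ be a sublist of a sparse array with $|W|\ge2^q/32$. If all its cells are empty and $\bar\zeta\ge m/2$, then $\mathcal I(\zeta)\ge|W|m/2$. Apply (5.5) with $\theta=\sqrt R$. The probability that this occurs together with $\mathcal N\le2^q$ is at most
$$2C_*\exp\big((C-m\sqrt R/128)\,2^q\big).$$

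By the Cauchy–Schwarz inequality, $W$ contains at least $|W|^2/\mathfrak e(W)$ distinct cells. Hence it contains $c2^q$ cells at mutual distance at least 2. By (5.2), these are all irregular with probability at most $C_*(CR^{2d}\delta_0)^{c2^q}$.

Choose $R$ large and then $\delta_0$ small, and sum over all arrays and sublists. Use Lemma 5.2 and $\mathbb P(\mathcal N>2^q)\to0$. Outside an event of limiting probability at most $64\delta$, every sparse array then has at most $2^q/16$ bad entries.

*Step 3: averaging.* The cube of a finite connected graph with at least three vertices has a Hamiltonian cycle [Ka]. So we can list the cells of $\mathcal A$ cyclically as $(c_i)$, without repetition, with $\operatorname{dist}(c_i,c_{i+1})\le3$.

Let $r_1,\dots,r_q$ be independent, with $r_l$ uniform on $\{1,\dots,\mathsf M^l\}$. For each $i$, the family $w\mapsto c_{i+\sum_lw_lr_l}$ is an array.

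Suppose $w$ and $w'$ have their highest differing bit in position $l$. Condition on all variables except $r_l$. One of the two cells is then fixed, and the other is uniform on $4^{l(d+1)}$ distinct cells. Their expected contribution to $\mathfrak e$ is therefore at most $C4^{-l}$. Summing, the expected energy is at most
$$2^q\Big(1+C\sum_l2^{l}4^{-l}\Big)\le C_12^q .$$
The array is thus sparse with probability at least $15/16$. On the event of Step 2, its expected fraction of bad entries is at most $1/8$.

All entries are within distance $6\mathsf M^q$ of $c_i$, so their $\phi$-weights are at most $2\phi(c_i)$. Multiply by $\phi(c_i)$ and sum over the cyclic index $i$. This gives (5.4). $\square$

### 5.4 Local Modification

Order the $S$ even free sites of the bottom pattern in a fixed way. Let $\mathfrak a$ be the arc starting at the $i$-th of them.

List the cells in the order in which $\mathfrak a$ first visits the sets $U_c$, breaking ties by a fixed rule. A cell in this list is *selected* if the earlier cells have total $\phi$-weight less than 1. The selected cells always have total weight less than 2. Define the events
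$$E_c=\{\mathfrak a\text{ is a crossing, and }c\text{ is selected and good}\},$$
$$E'_c=\{\mathfrak a\text{ ends at pin }j\text{, and }c\text{ is selected}\}.$$

**Lemma 5.4.** If $R$ is large in terms of $S$, then $\mathbb P(E_c)\le C_0\mathbb P(E'_c)$, where $C_0$ depends only on $d,S,R,\delta_0$.

*Proof.* Let $c=(B,k)$. Call a link *inner* if it touches $B\times I_k$. Condition on everything except the inner links. Whether $c$ is selected is then determined, since it depends only on $\mathfrak a$ up to its first visit to $U_c$.

Suppose that some configuration $\omega\in E_c$ of positive weight is compatible with the conditioning. We show that $E'_c$ then has conditional probability at least $1/C_0$.

*What has to be connected.* The non-inner links cut the time lines of $U_c$ into boundedly many oriented segments, each of length at least $\delta_0$. Consider each arc of $\omega$ that starts at a free end and meets $U_c$. Its *entry* is the first initial point of a segment that it visits. Its *exit* is the last final point of a segment that it visits. For $\mathfrak a$, replace the exit by that of a $j$-arc meeting $U_c$, which exists because $c$ is good.

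We obtain at most $2S$ disjoint pairs of *terminals*. Any choice of inner links that joins each entry to its assigned exit within $U_c$ realizes $E'_c$. It creates no forbidden arc, because all other arcs starting at free ends keep their endpoints.

*Construction of the links.* Give each terminal a time *window* of length $\delta_0/(100S)$ on its segment, with all windows disjoint. For terminals at sites of $B^+\setminus B$, place the window at a distance between $\delta_0/4$ and $\delta_0/2$ from the terminal. Terminals at sites of $B$ lie at an endpoint of $I_k$. Place their windows within $\delta_0/4$ of that endpoint.

For large $R$, there is a sub-box $B_0\subset B$ of side $20S$ containing no terminal. At each endpoint of $I_k$, order the windows of the terminals in $B$ so that terminals nearer to $B_0$ have windows nearer to that endpoint.

Give each pair a *column*, that is, a site in the interior of $B_0$. Choose the columns at mutual sup-distance at least 3. Take the column even if the entry window precedes the exit window, and odd otherwise.

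Join each terminal to its column by a self-avoiding lattice path. Let it go first to $B_0$ along a shortest path, and then continue inside $B_0$, avoiding the other columns. Orient it away from an entry and towards an exit. Put one link on each edge of this path, inside the window of the terminal. Use the upper half of the window if the edge leaves an even site, and the lower half otherwise. Use no other inner links.

The strand from an entry now follows its path, travels along its column to the exit window, and follows the second path to the exit. Different strands do not interfere, for three reasons:

- the windows are disjoint;
- each path avoids the other columns;
- by the placement and ordering of the windows, no path meets the time line between another terminal and its window.

Such inner configurations have Poisson probability at least $c(d,S,R,\delta_0)>0$.

*Comparison of weights.* Loops avoiding $U_c$ contribute a fixed factor. If there are $r$ inner links, the other loops contribute a factor between $1$ and $2^{C+2r}$, which has bounded Poisson expectation. The arcs contribute at most 1, and at least $2^{-2S}$ when none is forbidden. This proves the lower bound on the conditional probability. $\square$

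### 5.5 Proof of Proposition 5.1

Suppose that $\mathfrak a$ is a crossing. It visits a cell of depth 0, so the selected cells have total weight at least 1.

Every selected cell contains time 0 or is adjacent to an earlier selected cell. Hence each connected component of the selected cells that reaches depth at most $\ell^2$ has at least $\varepsilon V/2\ge\mathsf M^q$ cells. The cells of depth above $\ell^2$ have total weight at most $V^3e^{-\ell}=o(1)$. So, whenever (5.4) holds for all such components, the good selected cells have weight at least $1/2$.

Lemmas 5.3 and 5.4 therefore give
$$\tfrac12\big(\mathbb P(\mathfrak a\text{ is a crossing})-64\delta-o(1)\big)\le\sum_c\phi(c)\mathbb P(E_c)\le2C_0\,\mathbb P(\mathfrak a\text{ ends at pin }j).$$
The events on the right are disjoint for $j=1,\dots,N$. Summing over $j$,
$$\lim_L\mathbb P(\mathfrak a\text{ is a crossing})\le4C_0/N+64\delta .$$
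The same argument with all orientations reversed applies to the arcs ending at the odd free sites of the bottom pattern.

Insert these bounds in (5.3), and let $\varepsilon\to0$ in Corollary 4.2. We obtain
$$\Big|1-\frac{\langle\chi|\chi_\theta\rangle_{e_3}}{\langle\chi|\chi\rangle_{e_3}}\Big|\le4S\Big(\frac{4C_0}N+64\delta\Big).$$
Since $C_0$ is independent of $N$ and $\delta$, the left side vanishes for all $\theta$. But
$$\langle\chi|\chi_\theta\rangle_{e_3}=\sum_Me^{iM\theta}\langle\chi^{(M)}|\chi^{(M)}\rangle_{e_3},$$
where $\chi^{(M)}\ne0$ spans the $J_3=M$ subspace of $\mathcal V_S$. All terms with $M\ne0$ must therefore vanish. $\square$

## 6 Proof of Theorems 1.1 and 1.2

**Lemma 6.1.** For each $S$ there is a rotation invariant unit vector $f_S\in\mathcal H_*$ such that $\mathcal V_S=\{Y(\nu)f_S\}$, where $Y$ ranges over the spherical harmonics of degree $S$.

*Proof.* Let $Y\mapsto p_Y$ be an equivariant isometry from the harmonics of degree $S$ onto $\mathcal V_S$. By Proposition 5.1, the form $\langle\cdot|\cdot\rangle_{e_3}$ depends only on the $M=0$ components. That component of $Y$ is proportional to $Y(e_3)$. By covariance and normalization,
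$$\langle p_{Y'}|p_Y\rangle_e=\overline{Y'(e)}\,Y(e).$$
It follows that $\|Y'(\nu)p_Y-Y(\nu)p_{Y'}\|=0$. For an orthonormal basis $(Y_i)$, put
$$f_S=(2S+1)^{-1}\sum_i\overline{Y_i}(\nu)\,p_{Y_i}.$$
This vector is invariant. Since $\sum_i|Y_i|^2=2S+1$, we get $Y(\nu)f_S=p_Y$. $\square$

*Proof of Theorem 1.2.* It suffices to show that $f_{S+1}$ is proportional to $f_S$, since $f_0=\psi_0$.

Put $\nu_+=\nu_1+i\nu_2$. Write $\psi_S=\nu_+^Sv_0$ and $\psi_{S+1}=\nu_+^{S+1}v_1$, where $v_0,v_1$ are non-zero multiples of $f_S,f_{S+1}$. By Schur's lemma, for $i,j\in\{0,1\}$ and continuous functions $g,\tilde g$ on the sphere,
$$\langle\tilde g(\nu)v_i|P_1|g(\nu)v_j\rangle=\iint\overline{\tilde g(b)}\,k_{ij}(a\cdot b)\,g(a)\,da\,db,$$
with
$$k_{ij}(z)=\sum_{l\ge0}(2l+1)\,\mathsf P_l(z)\,\langle Y_l(\nu)v_i|P_1|Y_l(\nu)v_j\rangle.$$
Here $\mathsf P_l$ is the Legendre polynomial, and $Y_l$ is any normalized harmonic of degree $l$. The series converges uniformly on $[-1,1]$ by (2.2).

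Take unit vectors $a,b\perp e_1$ with $a_2b_2\ne0$. By Proposition 2.2, the polynomial
$$(w,w')\mapsto\langle\psi_S+\bar w'\psi_{S+1}|\,e^{rb\cdot\nu}P_1e^{ra\cdot\nu}\,|\psi_S+w\psi_{S+1}\rangle$$
is zero-free or identically zero on $\{\operatorname{Re}w>0,\ \operatorname{Re}w'>0\}$. Normalize and let $r\to\infty$. The same alternative then holds for
$$k_{00}+s\,k_{01}+s'k_{10}+ss'k_{11},\qquad s=ia_2w,\quad s'=-ib_2w',\tag{6.1}$$
where $k_{ij}=k_{ij}(a\cdot b)$.

Each value $a\cdot b\in(-1,1)$ occurs with all four choices of the signs of $a_2$ and $b_2$. So (6.1) either vanishes identically or has no zero with $s$ and $s'$ both non-real. If $\det(k_{ij})\ne0$, its zero set would be the graph of a Möbius transformation, which does contain such points. Hence $\det(k_{ij}(z))=0$ on $(-1,1)$, and by continuity at $z=1$.

The matrix $(k_{ij}(1))$ is a sum of positive semidefinite matrices. Its term $l=0$, namely $(\langle v_i|P_1|v_j\rangle)$, must therefore be singular. Since $P_1$ is injective on $\mathcal H$, the vectors $v_0$ and $v_1$ are proportional. $\square$

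*Proof of Theorem 1.1.* By Theorem 1.2, $P_tY(\nu)\psi_0=e^{-t\mathcal E(S)}Y(\nu)\psi_0$ for every harmonic $Y$ of degree $S$. By (2.4), triple commutators of $P_t$ with components of $\nu$ are $O(t^{3/2})$.

Take the triple commutator with $\nu_+$, between $\nu_+^{S+3}\psi_0$ and $\nu_+^S\psi_0$. Its term of order $t$ must vanish, so
$$\mathcal E(S+3)-3\mathcal E(S+2)+3\mathcal E(S+1)-\mathcal E(S)=0.$$
Thus $\mathcal E$ is a polynomial of degree at most two, with $\mathcal E(0)=0$.

Now take the triple commutator with $\nu_3$, between $\nu_3\psi_0$ and $\psi_0$. The spherical means of $\nu_3^2$ and $\nu_3^4$ are $1/3$ and $1/5$. We obtain
$$\tfrac8{15}-\tfrac45e^{-t\mathcal E(1)}+\tfrac4{15}e^{-t\mathcal E(2)}=O(t^{3/2}).$$
Hence $\mathcal E(2)=3\mathcal E(1)$, and so
$$\mathcal E(S)=\tfrac12\mathcal E(1)\,S(S+1).$$
Since the ultrafilter was arbitrary, the theorem follows. $\square$

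## 7 Proof of Theorem 1.3

In the Marshall basis, the ground state process has generator $-\psi^{-1}K\psi$. Put $\xi_t=n_3(\eta_{tV})/m_L$ and $\kappa=\lim\kappa_L$.

**Convergence of finite-dimensional distributions.** For polynomials $g_i$ and times $t_1<\dots<t_k$,
$$\mathbb E\prod_ig_i(\xi_{t_i})\to\langle\psi_0|g_k(\nu_3)P_{t_k-t_{k-1}}\cdots P_{t_2-t_1}g_1(\nu_3)|\psi_0\rangle.$$
By Section 6, the isometry $g\mapsto g(\nu)\psi_0$ of $L^2(\mathbb S^2)$ into $\mathcal H_*$ intertwines $e^{t\kappa\Delta}$ with $P_t$. The limit is therefore the corresponding moment of the stationary Brownian motion with generator $\kappa\Delta$.

**Tightness.** On $[0,t_*]$, the Lyons–Zheng decomposition [LZ] reads
$$\xi_t-\xi_0=\tfrac12M_t-\tfrac12(\hat M_{t_*}-\hat M_{t_*-t}).$$
Here $M$ and $\hat M$ are the Dynkin martingales of the process and of its time reversal.

The total jump rate of $\eta$ is $H_{\eta\eta}-E_L(0)\le dV$, and each jump changes $n_3$ by $4/V$. So both martingales have jumps $O(1/V)$, and their predictable brackets grow at rate at most $16d/m_L^2$. They are therefore tight with continuous limit points, and so is $\xi$.

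The sequence $\kappa_L$ stays in a compact subset of $(0,\infty)$. Rescaling time by $\kappa_L$ therefore gives the same limit along every ultrafilter. $\square$
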